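\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Comod}{\mathrm{Comod}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ot}{\otimes}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\proof}{\par\noindent{\bf Proof:}\quad}
\newcommand{\qed}{\hfill$\blacksquare$\par}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}
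\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemma}[prop]{Lemma}

\begin{document}
\title{On Involutive Coquasitriangular Hopf Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Etingof and Gelaki [EG1, Theorem 3.3] determined the cotriangular Hopf
algebras which are {\em pseudoinvolutive}, meaning that the trace of $S^2$ on
each finite-dimensional subcoalgebra is its dimension. They are the Hopf
$2$-cocycle twists of function algebras. In particular, every {\em involutive}
($S^2=I$) cotriangular Hopf algebra comes from a group. Behind this is
Deligne's theorem [De]: if the categorical dimensions in a symmetric tensor
category are non-negative integers, then it is the comodule category of a
commutative, and hence involutive, Hopf algebra.

In this paper we ask what happens when the symmetry is replaced by a braiding.
The basic braided categories are those of quantum groups. The usual quantized
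function algebras are far from involutive. Nevertheless, for certain irrational
$q$ all their categorical dimensions are positive integers. We show that for
$PGL_n$ this numerical condition is again sufficient (see Section 3).

\medskip\noindent
{\bf Theorem} Let $n\ge2$, and let $q$ not be a root of unity. The
representation category of quantum $PGL_n$ is the comodule category of an
involutive Hopf algebra if and only if its categorical dimensions are
non-negative integers. This happens exactly when $q^2+q^{-2}$ is an integer
$\ge3$.
\medskip

For $n=2$ the required Hopf algebras are the quantum permutation groups [Ba].
For $n\ge3$ we know of no earlier example. Gurevich's gluing construction [Gu]
gives Hopf algebras with these comodule categories and non-classical
dimensions, but they are never involutive (Remark \ref{levi}). The closest
precedents are an isolated example of type $B_2$ coming from the Higman--Sims
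graph [Ja, Ku2], and the constructions from groups acting on buildings in [VV]
and, in positive characteristic, [CJ].

The difficulty is to find the Hopf algebras. Under the hypothesis of the
theorem, $q^2$ is a unit in a real quadratic field. In Section 4 we construct a
solution of the braid relation whose coefficients are values of Faddeev's
quantum dilogarithm at points of this field. Such values were introduced by
Shintani [Sh] in connection with Stark's conjectures (see also [Ko]). They
satisfy a finite pentagon identity, which to our knowledge is due to Radchenko
and Wheeler [RW]; we prove the version we need. Our key observation is that
this identity, together with invariance under the unit $q^2$, yields
representations of all the Hecke algebras, and that the natural trace on these
representations is exactly the quantum trace for $GL_n$.

In Section 5 we write down some of the resulting R-matrices.

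In Section 6 we conjecture that our Hopf algebras can be chosen to be compact
quantum groups. We do not prove this in general. For $n=3$ and odd
$N=q^2+1+q^{-2}$ we deduce it from the existence of a Heisenberg orbit of $N^2$
equiangular lines in $\C^N$. As an unconditional consequence, $SU_q(3)$ with
$q=1+\sqrt2$ is monoidally equivalent to a compact quantum group of Kac type,
whose dual has property (T).

Section 7 contains some questions.

We work over $\C$ (but see Remark \ref{field}), and write
$e(z):=e^{2\pi iz}$.

\section{Hecke Algebras and Fiber Functors}

Let $q\in\C^\times$ not be a root of unity, and put
$$[k]:=\frac{q^k-q^{-k}}{q-q^{-1}},\qquad m:=q^2+q^{-2}.$$
Let $\Rep_q(GL_n)$ be the category of finite-dimensional
$U_q(\mathfrak{gl}_n)$-modules of type $1$. It is a semisimple ribbon category.
It is graded by $\Z$, with the vector representation $V$ in degree $1$, and
$\Rep_q(PGL_n)$ is its part of degree $0$. As monoidal categories, both depend
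only on $n$ and $m$. The categorical dimension $\dim_c(Y)$ is the value of the
character of $Y$ at
$$t_q:=\mathrm{diag}(q^{n-1},q^{n-3},\dots,q^{1-n}).$$
We write $\tr_Y:\End(Y\ot Z)\to\End(Z)$ for the categorical partial trace, and
$\Tr$ for traces and partial traces of linear operators.

The Hecke algebra $\HH_k$ has generators $T_1,\dots,T_{k-1}$, subject to the
braid relations and $T_i^2=(q-q^{-1})T_i+1$. It is semisimple. We identify
$\HH_{k-1}$ with the subalgebra generated by $T_2,\dots,T_{k-1}$. We use two
standard facts (see [Ji, VJ]).

\medskip\noindent
(H1) The braiding gives surjections $\HH_k\to\End(V^{\ot k})$, compatible with
the maps $\HH_k\ot\HH_l\to\HH_{k+l}$.

\smallskip\noindent
(H2) We have $\HH_k=\HH_{k-1}+\HH_{k-1}T_1\HH_{k-1}$. There is a unique
$\HH_{k-1}$-bimodule map $E:\HH_k\to\HH_{k-1}$ with $E(1)=1$ and
$E(T_1)=q^n/[n]$, and it induces $[n]^{-1}\tr_V$ on $\End(V^{\ot k})$.
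\medskip

A {\em fiber functor} is an exact faithful monoidal functor to
finite-dimensional vector spaces. By Tannakian reconstruction, a fiber functor
$F$ on a tensor subcategory $\mathcal C$ of $\Rep_q(GL_n)$ amounts to a Hopf
algebra $A$ with a monoidal equivalence $\mathcal C\cong\Comod_{f.d}(A)$. Such
an $A$ is cosemisimple and coquasitriangular. The pivotal structure gives a
monoidal automorphism $u$ of $F$, that is, a grouplike element of $A^*$, such
that
\begin{equation}\label{piv}
F(\tr_Y\phi)=\Tr_{F(Y)}\big((u\ot1)F(\phi)\big),\qquad \phi\in\End(Y\ot Z).
\end{equation}
The map $S^2$ is conjugation by $u$ or $u^{-1}$, depending on conventions. So
if $A_Y$ is the coefficient coalgebra of a simple object $Y$, then
\begin{equation}\label{s2}
\Tr(S^2|_{A_Y})=\Tr(u|_{F(Y)})\,\Tr(u^{-1}|_{F(Y)})=\dim_c(Y)^2 .
\end{equation}

\section{The Main Theorem}

\begin{Theorem}\label{main}
Let $n\ge2$, and let $q\in\C^\times$ not be a root of unity. The following are
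equivalent:

\noindent
(i) $\Rep_q(PGL_n)$ is monoidally equivalent to $\Comod_{f.d}(A)$ for an
involutive Hopf algebra $A$.

\noindent
(ii) The same holds for a pseudoinvolutive Hopf algebra $A$.

\noindent
(iii) All categorical dimensions in $\Rep_q(PGL_n)$ are non-negative integers.

\noindent
(iv) $m=q^2+q^{-2}$ is an integer $\ge3$.

\noindent
In (i) and (ii), the dimension of each $A$-comodule equals its categorical
dimension.
\end{Theorem}

\begin{Remark}{\rm
The adjoint comodule of $A$ has dimension $[n]^2-1>n^2-1$. So, in contrast with
the cotriangular case, $A$ is not a Hopf $2$-cocycle twist of a function algebra
or of the quantized function algebra of $PGL_n$. The boundary value $m=2$ is the
situation of [EG1], where $S^2$ is now known to be locally unipotent [EG2].}
$\Box$
\end{Remark}

\begin{Remark}\label{levi}{\rm
A fiber functor as in (i) cannot factor through restriction to a proper Levi
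subgroup, as those obtained by gluing in [Gu] do. Indeed, $S^2=I$ makes $u$
central, so $u=1$, because $\Rep_q(PGL_n)$ has no nontrivial grading. If the
functor factored, the grouplike element $u'$ defined by the ribbon structure of
the Levi subgroup would act by a power of $q$ on each simple summand of the
adjoint representation, and some of the exponents would be nonzero. This
contradicts $\Tr(u')=\Tr(u'^{-1})$. Gluing does give (iv)$\Rightarrow$(ii) for
odd $n$. The substance of the theorem is (iv)$\Rightarrow$(i).} $\Box$
\end{Remark}

\begin{Remark}\label{field}{\rm
Analysis is used only to solve the finitely many polynomial equations, with
algebraic coefficients, listed in Proposition \ref{dilog}. By the
Nullstellensatz, the Hopf algebras in (i) therefore exist over every
algebraically closed field of characteristic $0$.} $\Box$
\end{Remark}

\section{The Proof of Theorem \ref{main}}

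\subsection{Hecke Generators in a Twisted Group Algebra}

In this subsection $m\ge3$ is an integer and $q>1$. Put
$$\ep:=q^2,\qquad \eta:=\ep^n,\qquad L:=\Z+\Z\ep .$$
Then $L$ is an order in the real quadratic field $\mathbb Q(\ep)$. Denote the
conjugation of this field by a bar, so that $\bar\ep=\ep^{-1}$. Let
$\ell(z):=(z-\bar z)/(\ep-\ep^{-1})$ be the coefficient of $\ep$ in $z$. Set
\begin{equation}\label{form}
\Gamma:=(\eta-1)^{-1}L/L,\qquad
\pair xy:=e\big(-\ell((\eta-1)x\bar y)\big).
\end{equation}
Let $\sigma$ be multiplication by $\ep$ on $\Gamma$; thus $\sigma^n=1$. The
form $\ell(x\bar y)$ is unimodular on $L$, so $\pair{\ }{\ }$ is a
nondegenerate bicharacter. It is $\sigma$-invariant, and it is symmetric
because $\ell(\bar z)=-\ell(z)$ and $\sigma^n=1$. Taking the norms of $\eta-1$
and $\ep-1$ gives
$$|\Gamma|=(\eta-1)^2/\eta=(q^n-q^{-n})^2,\qquad
|\Gamma^\sigma|=(q-q^{-1})^2 .$$

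The next proposition is proved in Subsection \ref{analysis}.

\begin{prop}\label{dilog}
There is a $\sigma$-invariant function $f:\Gamma\to\C^\times$ with
$f(0)=\eta-1$ and the following properties. Put $f_-(x):=f(x)$ for $x\ne0$, and
$f_-(0):=1-\eta^{-1}$.

\noindent
(a) The function $\theta(x):=f(x)f_-(-x)/|\Gamma|$ satisfies
$\theta(x+y)=\theta(x)\theta(y)\pair xy$.

\noindent
(b) For all $(x,w)\ne(0,0)$,
$$\sum_{a\in\Gamma}\frac{f(a+x)}{f_-(a)}\pair aw=\frac{f(x)f(w)}{f_-(x+w)} .$$
\end{prop}

Let $H:=(\sigma-1)\Gamma$. This is the orthogonal complement of
$\Gamma^\sigma$, so $|H|=[n]^2$. On $H$ we have
$1+\sigma+\dots+\sigma^{n-1}=0$. Define a nondegenerate bicharacter on $H$ by
$$\beta(x,y):=\pair xw,\qquad\mbox{where }(\sigma-1)w=y .$$
It is not symmetric in general. For $x,y\in H$ we have
\begin{equation}\label{beta}
\beta(x,\sigma y)=\beta(y,x)^{-1},\qquad f(x)f_-(-x)\beta(x,x)=|\Gamma| .
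\end{equation}
To see this, write $x=(\sigma-1)v$ and $y=(\sigma-1)w$. The first identity says
that $\pair{\sigma v-v}{\sigma w}=\pair v{w-\sigma w}$. For the second, note
that $\theta$ is even and $\sigma$-invariant. So $\theta(v)^2=\pair vv$ by (a),
and $\theta(x)=\pair vv\pair{\sigma v}v^{-1}=\beta(x,x)^{-1}$.

\begin{lemma}\label{star}
For all $x,y\in H$,
\begin{equation}\label{st}
f(y)\sum_{a+b=x}f(a)f(b)\,\beta(a,y-b)=
f(x)\sum_{a+b=y}f(a)f(b)\,\beta(x-b,a),
\end{equation}
where $a,b$ run over $H$.
\end{lemma}
\proof For $x=y=0$ the two sides coincide, so assume $(x,y)\ne(0,0)$. For
$s\in H$ put
$$P(x,s):=\sum_{a\in H}\frac{f(a+x)}{f_-(a)}\beta(a,s).$$
Averaging Proposition \ref{dilog}(b) over $w$ in a coset of $\Gamma^\sigma$
restricts the sum over $a$ to $H$. Hence
\begin{align*}
P(x,x-y)&=\frac{f(x)}{|\Gamma^\sigma|}
\sum_{(\sigma-1)w=x-y}\frac{f(w)}{f_-(x+w)},\\
P(y,\sigma(x-y))&=\frac{f(y)}{|\Gamma^\sigma|}
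\sum_{(\sigma-1)w'=\sigma(x-y)}\frac{f(w')}{f_-(y+w')} .
\end{align*}
The substitution $w'=\sigma w$ identifies the two sums on the right term by
term, since $f(\sigma w)=f(w)$ and $y+\sigma w=x+w$. Therefore
$$f(y)P(x,x-y)=f(x)P(y,\sigma(x-y)).$$
Now replace $a$ by $-a$ in the definition of $P$. By (\ref{beta}),
\begin{align*}
|\Gamma|\,P(x,x-y)&=\sum_{a\in H}f(a)f(x-a)\,\beta(a,a-x+y),\\
|\Gamma|\,P(y,\sigma(x-y))&=\sum_{a\in H}f(a)f(y-a)\,\beta(a+x-y,a).
\end{align*}
This gives (\ref{st}). \qed

\medskip
Let $\BB_k$ be the algebra with generators $v_i(a)$, where $1\le i\le k-1$ and
$a\in H$, and relations $v_i(0)=1$,
\begin{equation}\label{rel}
v_i(a)v_i(b)=\beta(a,b)^{-1}v_i(a+b),\qquad
v_i(a)v_{i+1}(b)=\beta(a,b)\,v_{i+1}(b)v_i(a),
\end{equation}
and $v_i(a)v_j(b)=v_j(b)v_i(a)$ for $|i-j|\ge2$. It is a twisted group algebra
of $H^{k-1}$. So it is semisimple, and the monomials
$v_1(a_1)\cdots v_{k-1}(a_{k-1})$ form a basis. Put
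$$g_i:=\frac1\kappa\sum_{a\in H}f(a)v_i(a),\qquad \kappa:=(q-q^{-1})|H| .$$
Braid generators of this shape, with Gaussian coefficients, appear in [GJ].

\begin{prop}\label{hecke}
The assignment $T_i\mapsto g_i$ defines a homomorphism $\rho_k:\HH_k\to\BB_k$.
The coefficient of $1$ in $g_i$ is $q^n/[n]$.
\end{prop}
\proof By (\ref{rel}), the coefficient of $v_{i+1}(y)v_i(x)$ in
$\kappa^3g_ig_{i+1}g_i$ is the left side of (\ref{st}). Its coefficient in
$\kappa^3g_{i+1}g_ig_{i+1}$ is the right side. So the braid relations hold.

Let $c_x$ be the coefficient of $v_i(x)$ in $\kappa^2g_i^2$. Putting $y=0$ in
(\ref{st}), we get
$$(\eta-1)c_x=f(x)\sum_{a\in H}f(a)f(-a)\beta(a,a)\beta(x,a).$$
By (\ref{beta}), $f(a)f(-a)\beta(a,a)$ equals $|\Gamma|$ for $a\ne0$ and
$\eta|\Gamma|$ for $a=0$. So the sum is $|\Gamma|(|H|\delta_{x,0}+\eta-1)$, and
$$c_x=|\Gamma|f(x)+|\Gamma||H|\delta_{x,0}.$$
Since $|\Gamma|=(q-q^{-1})\kappa$ and $|\Gamma||H|=\kappa^2$, this says that
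$g_i^2=(q-q^{-1})g_i+1$. Finally, $(\eta-1)/\kappa=q^n/[n]$. \qed

\medskip
The quadratic relation, taken by itself, is a version of the twisted
convolution identity conjectured in [AFK] (see also [RW]).

\subsection{The Proof of Theorem \ref{main}}

The implication (i)$\Rightarrow$(ii) is trivial.

\medskip\noindent
$(ii)\Rightarrow(iii)$.

Let $F$ be the fiber functor of $A$. By (\ref{s2}), $\dim_c(Y)=\pm\dim F(Y)$ for
simple $Y$. Both dimensions are additive and multiplicative. So, by the
equality case of the triangle inequality, all constituents of a product of two
simple objects have the same sign. A simple object of $\Rep_q(PGL_n)$ has a
nonzero weight space of weight $0$. Hence it occurs, together with the unit
object, in $Z\ot Z^*$ for a simple $Z$ of sufficiently dominant highest weight.
So all signs are positive. This proves (iii) and the last sentence of the
theorem.

\medskip\noindent
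$(iii)\Rightarrow(iv)$.

Characters separate the semisimple conjugacy classes of $PGL_n$. So for each
automorphism $\gamma$ of $\C$, the elements $\gamma(t_q)$ and $t_q$ are
conjugate in $PGL_n$. Comparing ratios of eigenvalues, we see that each of
$q^2$ and $\gamma(q^2)$ is a power of the other. Thus
$\gamma(q^2)=q^{\pm2}$, and $m$ is rational. The dimension $[n]^2-1$ of the
adjoint representation is a nonconstant monic integer polynomial in $m$, so
$m\in\Z$. As $q$ is not a root of unity, $|m|\ge3$.

Suppose $m\le-3$. We may assume $-1<q^2<0$. By Weyl's formula,
$$\dim_c(V_\lambda)=q^{-2(\lambda,\rho)}\prod_{\alpha>0}
\frac{1-q^{2(\lambda+\rho,\alpha)}}{1-q^{2(\rho,\alpha)}}$$
has sign $(-1)^{(\lambda,\rho)}$. This is negative for
$\lambda=4\rho+\alpha_1$, a contradiction.

\medskip\noindent
$(iv)\Rightarrow(i)$.

We may assume $q>1$. We construct a fiber functor in four steps.

\medskip\noindent
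{\em Step 1: $\rho_k$ factors through $\End(V^{\ot k})$.}
Identify $\BB_{k-1}$ with the subalgebra of $\BB_k$ generated by the $v_i(a)$
with $i\ge2$. Let $E:\BB_k\to\BB_{k-1}$ be the projection which kills the
monomials with $a_1\ne0$. It is a bimodule map, and $E(g_1)=q^n/[n]$. By (H2),
\begin{equation}\label{exp}
E\circ\rho_k=\rho_{k-1}\circ E .
\end{equation}
Let $\tau:\BB_k\to\C$ be the coefficient of $1$. Iterating (\ref{exp}), we find
that $\tau(\rho_k(h))$ is $[n]^{-k}$ times the categorical trace of $h$ on
$V^{\ot k}$. The kernel of $\HH_k\to\End(V^{\ot k})$ is generated by an
idempotent $p$, and $\tau(\rho_k(p))=0$. But $\tau$ is the normalized trace of
the regular representation of $\BB_k$, so the idempotent $\rho_k(p)$ is zero.

\medskip\noindent
{\em Step 2: an action of $\BB_{jn}$ on a tensor power.}
Let $\mathbf v=v_1(a_1)\cdots v_{k-1}(a_{k-1})$, and put $a_0=a_k=0$. By
(\ref{rel}) and (\ref{beta}),
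\begin{equation}\label{comm}
v_i(b)\,\mathbf v=
\beta\big(b,\;a_{i+1}-(1+\sigma)a_i+\sigma a_{i-1}\big)\,\mathbf v\,v_i(b).
\end{equation}
So $\mathbf v$ is central if and only if
$a_i=(1+\sigma+\dots+\sigma^{i-1})a_1$ for all $1\le i\le k$. For $k=n+1$ this
gives $a_1=a_{n+1}=0$. The center is spanned by monomials, so
$\BB_{n+1}=\End(W)$ for a vector space $W$, and
$$\dim W=|H|^{n/2}=[n]^n .$$
A monomial other than $1$ is conjugate to a different multiple of itself, so
its trace on $W$ is zero.

For $a\in H$ let $z(a)\in\BB_{n+1}$ be the monomial with
$a_i=(\sigma+\dots+\sigma^{i-1})a$. Note that this formula gives $a_1=0$ and
$a_{n+1}=0$. By (\ref{comm}), $z(a)$ commutes with $v_2(b),\dots,v_n(b)$, and
$$z(a)v_1(b)=\beta(a,b)\,v_1(b)z(a).$$
Since $z(a)$ does not involve $v_1$, the elements $z(a)$ commute with each
other. A symmetric $2$-cocycle on $H$ is a coboundary, so after rescaling we
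have $z(a)z(b)=z(a+b)$.

Define $\pi_j:\BB_{jn}\to\End(W^{\ot j})$ as follows. For $1\le l\le n-1$, let
$v_{in+l}(a)$ act by $v_l(a)$ on the factor $i+1$. Let $v_{in}(a)$ act by
$v_n(a)\ot z(a)$ on the factors $i$ and $i+1$. The properties of $z$ show that
the defining relations of $\BB_{jn}$ hold. By construction, $\pi_{i+j}$
restricts to $\pi_i\ot\pi_j$ on $\BB_{in}\ot\BB_{jn}$.

A monomial acts on the first factor by $v_1(a_1)\cdots v_n(a_n)$, where $a_n=0$
if $j=1$. This operator is traceless unless $a_1=\dots=a_n=0$. So the partial
trace over the first factor satisfies
\begin{equation}\label{ptr}
\Tr_W\circ\pi_j=[n]^n\,\pi_{j-1}\circ E^n .
\end{equation}

\medskip\noindent
{\em Step 3: the fiber functor.}
Put $U:=V^{\ot n}$. Let $\PP$ be the category of direct sums of summands of the
$U^{\ot j}$; it consists of the polynomial representations of degree divisible
by $n$. There are no nonzero morphisms between different powers of $U$. So by
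(H1) and Steps 1 and 2, the maps $\pi_j\rho_{jn}$ define a monoidal functor $F$
on $\PP$ with $F(U)=W$. By (H2), (\ref{exp}) and (\ref{ptr}),
\begin{equation}\label{pres}
F(\tr_U\phi)=\Tr_WF(\phi),\qquad \phi\in\End(U\ot Z),\ Z\in\PP .
\end{equation}
Iterating, we see that $F$ preserves traces. Thus $\dim F(Y)=\dim_c(Y)>0$ for
all nonzero $Y\in\PP$. In particular $F(D)$ is a line, where $D\subset U$ is
the quantum determinant representation.

We extend $F$ to all objects $Y$ of degree divisible by $n$ by inverting $D$.
For large $k$ we have $D^{\ot k}\ot Y\in\PP$, and we set
$$F(Y):=F(D)^{\ot(-k)}\ot F(D^{\ot k}\ot Y).$$
The monoidal structure of $F$ on $\PP$ makes this independent of $k$. It also
gives natural isomorphisms $F(P)\ot F(Y)\cong F(P\ot Y)$ for
$P\in\PP\ot D^{\ot k}$, compatible with tensoring on the left by $\PP$.
Applying them to $P\ot Y\ot Y'$, with $P$ a high power of $D$, we get
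isomorphisms $F(Y)\ot F(Y')\cong F(Y\ot Y')$. These are associative, because
both bracketings come from the same decomposition of
$F(P\ot Y\ot Y'\ot Y'')$. So $F$ is a fiber functor.

\medskip\noindent
{\em Step 4: $u=1$.}
Let $Z:=U^*\ot D^{\ot k}$, with $k$ so large that $Z\in\PP$. Let
$\phi\in\End(U\ot Z)$ be the composite $U\ot U^*\to\mathbf 1\to U\ot U^*$ of the
duality maps, tensored with the identity of $D^{\ot k}$. The functor $F$ takes
the duality maps to nondegenerate tensors. So the map
$x\mapsto\Tr_W((x\ot1)F(\phi))$ is injective on $\End(W)$. Comparing
(\ref{piv}) with (\ref{pres}), we get $u=1$ on $W$. Since $u$ is monoidal,
$u=1$ on $F(Y)$ for all $Y$.

The Hopf algebra of the restriction of $F$ to $\Rep_q(PGL_n)$ is therefore
involutive. \qed

\subsection{Proof of Proposition \ref{dilog}}\label{analysis}

We evaluate a beta integral and then turn it into a finite sum of residues. The
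latter method comes from [GK] and, at quadratic points, from [RW]. No result of
those papers is used.

The input is Faddeev's function (see [FKV, Appendix]). There is a meromorphic
function $\psi$ on $\C$ with
$$\psi(t+\eta)=(1-e(t))\psi(t),\qquad \psi(t+1)=(1-e(t/\eta))\psi(t),$$
which tends to $1$ as $\im t\to+\infty$, uniformly in vertical strips. Its poles
are $-k\eta-l$ with integers $k,l\ge0$, its zeros are $k\eta+l$ with
$k,l\ge1$, and all of them are simple. In the usual notation,
$\psi(t)=1/e_b\big(i(t-\frac{1+\eta}2)/b\big)$ with $b=\sqrt\eta$.

\medskip\noindent
{\em The group $M$.}
Let $c:=\ell(\eta)$, a positive integer, and let
$$M:=\{(z_1,z_2)\in(\C/\Z)^2\ |\ z_1-\eta z_2\in L\}.$$
The map $\iota(s):=(s,s/\eta)$ embeds $\C$ in $M$. The quotient is
$L/(\Z+\Z\eta)$, which is cyclic of order $c$. So $M$ is a complex Lie group
with $c$ components. Put
$$\om_1:=(\ep,0),\qquad \om_2:=(0,-\ep),\qquad \om:=\om_1-\om_2,\qquad
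\Lambda:=\Z_{\ge0}\,\om_1+\Z_{\ge0}\,\om_2 .$$
Since $L=\Z+\Z\ep=\Z\eta+\Z\eta\ep$, each $\om_j$ generates $M/\iota(\C)$. Also
$c\om_1=\iota(\eta)$ and $c\om_2=\iota(1)$. Define a homomorphism $t:M\to\C$ by
$c\xi=\iota(c\,t(\xi))$. It is a coordinate on each component, and
$t(\om_1)=\eta/c$, $t(\om_2)=1/c$. As $\eta$ is irrational, we have:

\medskip\noindent
$(*)$ A meromorphic function on $M$, or on $\{\im t>0\}$, which is invariant
under $\om_1$ and $\om_2$ is constant.
\medskip

Put $X_j(z_1,z_2):=e(z_j)$. Define a bicharacter on $M$ by
$$\pair{\iota(s)+k\om_1}{\xi}:=e(c\,s\,t(\xi)/\eta)\,X_1(\xi)^k .$$
It is well defined because $X_1(\xi)^c=e(c\,t(\xi))$. Checking on the
generators $\iota(s)$ and $\om_1$ shows that it is symmetric and that
$\pair{\om_j}\xi=X_j(\xi)$. Moreover,
$|\pair\xi\nu|=|e(c\,t(\xi)t(\nu)/\eta)|$.

Let
$$\Delta:=\{X_1=X_2\}=\{(z,z)\ |\ (\eta-1)z\in L\}.$$
The coordinate $t$ is real on $\Delta$. We have
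$\Delta\cap(\Z\om_1+\Z\om_2)=\Z\om$ and $\Delta/\Z\om=\Gamma$. The bicharacter
of $M$ induces (\ref{form}) on $\Gamma$. Indeed,
$(z,z)=\iota(\eta z)+k\om_1$ with $k=-\ell((\eta-1)z)$. Hence, with $k'$ defined
in the same way from $z'$,
$$\pair{(z,z)}{(z',z')}=e(c\eta zz'+k'\eta z+kz').$$
On substituting the definition of $\ell$ for $c,k,k'$, the terms in $zz'$
cancel, and the argument of $e$ becomes $-\ell((\eta-1)z\bar z')$.

\medskip\noindent
{\em The function $f$.}
For $\xi\in M$ put
$$\Psi(\xi):=\prod\psi\big(t(\xi+i\om_1+j\om_2)\big),$$
the product being over the pairs $0\le i,j<c$ with
$\xi+i\om_1+j\om_2\in\iota(\C)$. Each $i$, and each $j$, occurs in exactly one
pair. Therefore
\begin{equation}\label{diff}
\Psi(\xi+\om_j)=(1-X_j(\xi))\Psi(\xi),\qquad j=1,2 .
\end{equation}
The poles of $\Psi$ are $-\Lambda$ and its zeros are $\om_1+\om_2+\Lambda$, all
simple. Also $\Psi\to1$ as $\im t\to+\infty$.

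Let $\Phi(\xi):=\Psi(\xi+\om_2)$. This function has no zeros or poles on
$\Delta$, and
$$\Phi(\xi+\om)/\Phi(\xi)=(1-X_1(\xi))/(1-X_2(\xi)).$$
This ratio is $1$ on $\Delta\setminus\{0\}$, and it is $\eta$ at $0$. So for
$\xi\in\Delta$ with class $x\in\Gamma$, we can define $f$ and $f_-$ by
\begin{equation}\label{deff}
(1-\eta^{-1})\frac{\Phi(\xi)}{\Phi(0)}=
\begin{cases}f(x)&\mbox{if }t(\xi)>0,\\ f_-(x)&\mbox{if }t(\xi)<t(\om).\end{cases}
\end{equation}
They agree for $x\ne0$, and $f(0)=\eta-1$, $f_-(0)=1-\eta^{-1}$.

\begin{lemma}
The function $f$ is $\sigma$-invariant.
\end{lemma}
\proof As $\ep$ is a quadratic irrational, $|1-e(k\ep)|\ge{\rm const}/k$. So
$$Q(z):=\exp\Big(-\sum_{k\ge1}\frac{e(kz)}{k(1-e(k\ep))}\Big)$$
is holomorphic for $\im z>0$, and $Q(z)=(1-e(z))Q(z+\ep)$. The function
$Q(z_2)/Q(z_1)$ on $\{\im t>0\}$ satisfies the same difference equations as
$\Phi$, and has the same limit at $+i\infty$. By $(*)$ it equals $\Phi$. All of
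this also holds for $n=1$. That case shows that $Q_1(z):=Q(z/\ep)/Q(z)$ extends
meromorphically to $\C$, with zeros and poles only in $L$.

Let $z\in(\eta-1)^{-1}L$, $z\notin L$. As $h\to0$ in the upper half plane,
$$\Phi(z,z)=\lim\frac{Q(z+h/\eta)}{Q(z+h)} .$$
Dividing $z$ and $h$ by $\ep$, we get
$$\frac{\Phi(z/\ep,z/\ep)}{\Phi(z,z)}=\lim\frac{Q_1(z+h/\eta)}{Q_1(z+h)}=1 .$$
This proves the lemma. \qed

\medskip\noindent
{\em Proof of (a).}
The function
$$\Theta(\xi):=\Psi(\xi+\om_1)\Psi(\om_2-\xi)=\Phi(\xi+\om)\Phi(-\xi)$$
has no zeros or poles. By (\ref{diff}), the shifts by $\om_1$ and $\om_2$
multiply it by $-e(\ep)X_1$ and $-X_2$. So $(*)$ applies to the function
$\xi\mapsto\Theta(\xi+\xi')/(\Theta(\xi)\pair\xi{\xi'})$, and
$$\Theta(\xi+\xi')\Theta(0)=\Theta(\xi)\Theta(\xi')\pair\xi{\xi'}.$$
On $\Delta$ we have $\theta=\Theta/\Theta(0)$, which proves (a).

It also follows that, uniformly in vertical strips,
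\begin{equation}\label{asym}
\Psi(\xi+\mu)/\Psi(\xi+\mu')=O\big(\pair\xi{\mu-\mu'}\big)
\qquad\mbox{as }\im t(\xi)\to-\infty .
\end{equation}

\medskip\noindent
{\em The beta integral.}
Write $\int_r$ for the integral in $t$, upwards, over the $c$ lines $\re t=r$.
Let $\mu,\nu\in M$ satisfy
$$\mu\notin-\Lambda,\qquad \re t(\nu)>0,\qquad
\re t(\mu+\nu)<t(\om_1+\om_2).$$
The poles of $h_\mu(\xi):=\Psi(\xi+\mu)/\Psi(\xi+\om_1+\om_2)$ lie in the
disjoint sets $\Lambda$ and $-\mu-\Lambda$. Choose $r>-\re t(\mu)$ outside
$t(\Lambda)$, and put
$$J(\mu,\nu):=\int_rh_\mu(\xi)\pair\xi\nu\,dt\;-\;
2\pi i\sum_{\xi\in\Lambda,\ t(\xi)<r}\Res_\xi\big(h_\mu\pair\cdot\nu\big).$$
The integrand decays exponentially at both ends, by (\ref{asym}). By Cauchy's
theorem $J$ does not depend on $r$. It is holomorphic in $(\mu,\nu)$.

\begin{lemma}\label{betaint}
$J(\mu,\nu)=\Psi(\mu)\Psi(\nu)/\big(\Phi(0)\Psi(\mu+\nu)\big)$.
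\end{lemma}
\proof By analytic continuation we may assume $0<\re t(\mu)<t(\om_2)$. Then we
can take $r<0$, so there are no residues. The strip in which $\nu$ varies is
wider than $t(\om_1)$ and $t(\om_2)$.

The function $(1-X_j)h_\mu$ is holomorphic for $r\le\re t\le r+t(\om_j)$. By
(\ref{diff}), its value at $\xi+\om_j$ is $(1-X_j(\xi+\mu))h_\mu(\xi)$.
Shifting the contour by $\om_j$, we get
$$J(\mu,\nu)-J(\mu,\nu+\om_j)=
X_j(\nu)\big(J(\mu,\nu)-X_j(\mu)J(\mu,\nu+\om_j)\big)$$
whenever $\nu$ and $\nu+\om_j$ lie in the strip. So the holomorphic function
$\nu\mapsto J(\mu,\nu)\Psi(\mu+\nu)/\Psi(\nu)$ is invariant under both shifts
within the strip. Extend it to $M$ by $\om_2$-periodicity. It is then
$\om_1$-periodic by analytic continuation, and hence constant by $(*)$.

To find the constant, let $\nu=\iota(s)$ with $s\to0^+$. Since $h_\mu\to1$ at
$+i\infty$ on each of the $c$ lines, $sJ(\mu,\nu)\to-\eta/2\pi i$. On the other
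hand, $s\Psi(\nu)=s\Phi(\nu)/(1-e(s/\eta))\to-\eta\Phi(0)/2\pi i$. So the
constant is $\Psi(\mu)/\Phi(0)$. \qed

\medskip\noindent
{\em Proof of (b).}
If $x=0$ and $w\ne0$, both sides equal $\eta-1$. Let $x\ne0$. Choose lifts
$\mu,\nu\in\Delta$ of $x,w$ with $t(\nu)>0$ and $t(\mu+\nu)<t(\om)$. Note that
$\mu\notin\Z\om_1+\Z\om_2$. Put
$$K(\xi):=\frac{\Phi(\xi+\mu)}{\Phi(\xi)}\cdot
\frac{\pair\xi\nu}{\pair\xi\om-1}.$$
By (\ref{asym}) and the choice of lifts, $K$ decays exponentially at both ends
of every vertical strip. The second fraction is $\om$-periodic, and
$\pair\xi\om=X_1/X_2$. Let $\alpha:=X_1(\mu)=X_2(\mu)$. From (\ref{diff}) and
the identity
$$(1-\alpha X_1)(1-X_2)-(1-\alpha X_2)(1-X_1)=(1-\alpha)(X_1-X_2)$$
we obtain
$$K(\xi+\om)-K(\xi)=(1-\alpha)\,h_\mu(\xi)\pair\xi{\nu+\om_2}.$$

Take a generic $r>\max(0,-t(\mu))$, and let $\Sigma$ be the strip
$r<\re t<r+t(\om)$. The last identity and the residue theorem give
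$$\frac{1-\alpha}{2\pi i}J(\mu,\nu+\om_2)=\sum_{\xi\in\Sigma}\Res_\xi K
-\sum_{\xi\in\Lambda,\ t(\xi)<r}\big(\Res_{\xi+\om}K-\Res_\xi K\big).$$
The poles of $K$ lie in the three disjoint sets $\Delta$, $\om_1+\Lambda$ and
$-\mu-\om_2-\Lambda$. The third set does not meet $\Sigma$. Since
$\om_1+\Lambda=(\om_2+\Lambda)+\om$, the terms with $\xi\ne0$ in the second sum
add up to the sum of the residues of $K$ on $(\om_1+\Lambda)\cap\Sigma$.
Therefore
$$\frac{1-\alpha}{2\pi i}J(\mu,\nu+\om_2)=
\sum_{\xi\in\Delta\cap\Sigma}\Res_\xi K-\Res_\om K+\Res_0K .$$
The set $\Delta\cap\Sigma$ contains exactly one lift of each $a\in\Gamma$. By
(\ref{deff}), the residue there is
$$\frac1{2\pi i(1-\eta^{-1})}\cdot\frac{f(a+x)}{f(a)}\pair aw .$$
The last two terms replace the denominator $f(0)$ by $f_-(0)$. Using Lemma
\ref{betaint} and $(1-\alpha)\Psi(\mu)=\Phi(\mu)$, we conclude that
$$\sum_{a\in\Gamma}\frac{f(a+x)}{f_-(a)}\pair aw=
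(1-\eta^{-1})\frac{\Phi(\mu)\Phi(\nu)}{\Phi(0)\Phi(\mu+\nu)}
=\frac{f(x)f(w)}{f_-(x+w)} .$$
This completes the proof of Proposition \ref{dilog}. \qed

\section{Examples of R-matrices}

In Section 4 the fiber functor was defined on $V^{\ot n}$. For many values of
$m$ it can be defined on $V$ itself.

\begin{Example}\label{rmat}{\rm
Let $n$ be odd. Then $N:=[n]$ is an integer, and $H\cong L/NL$. Suppose that
$s^2-ms+1=0$ for some $s\in\Z/N$ with $s^2-1$ invertible. Then $H$ is the sum of
the eigenspaces of $\sigma$ with eigenvalues $s$ and $s^{-1}$. Each is cyclic of
order $N$, and $\beta$ is trivial on each. By (\ref{beta}), in the corresponding
coordinates $a=(a_+,a_-)$,
$$\beta(a,b)=\zeta^{\,a_+b_--a_-b_+/s}$$
for a primitive $N$-th root of unity $\zeta$. Let $\mathsf X,\mathsf Z$ be
operators on $\C^N$ with $\mathsf X^N=\mathsf Z^N=1$ and
$\mathsf{XZ}=\zeta\mathsf{ZX}$. The operators
$$v(a):=\zeta^{a_+a_-}\,\mathsf X^{a_+}\mathsf Z^{-a_-}\ot
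\mathsf X^{-a_+}\mathsf Z^{a_-/s},$$
placed in adjacent tensor factors, satisfy (\ref{rel}). By Proposition
\ref{hecke},
$$R:=\frac1{(q-q^{-1})N^2}\sum_{a\in H}f(a)v(a)\in\End(\C^N\ot\C^N)$$
satisfies the braid relation and $(R-q)(R+q^{-1})=0$. Both ordinary partial
traces of $R$ equal $q^nI$. As in Steps 1, 3 and 4, we get an involutive Hopf
algebra with comodule category $\Rep_q(GL_n)$, in which $V$ has dimension $N$.
The exterior algebra of $R$ has Hilbert series
$\prod_{i=1}^n(1+q^{n+1-2i}z)$.} $\Box$
\end{Example}

\begin{Example}{\rm
The hypothesis of Example \ref{rmat} holds for
$$(n,m,N,s)=(3,6,7,2),\qquad(5,3,11,5),\qquad(7,3,29,7).$$
In the second case $q$ is the golden ratio, and the exterior powers have
dimensions $1,11,33,33,11,1$.

For each odd $n$, the hypothesis holds whenever $m=d^2+2$ with $d$ even and
prime to $n$. Indeed, $N\equiv n$ modulo $d^2$, so $N$ is odd and prime to $d$.
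The integer $N':=(q^n+q^{-n})/(q+q^{-1})$ satisfies
$(d^2+4)N'^2=d^2N^2+4$. So the discriminant $m^2-4=d^2(d^2+4)$ is an invertible
square modulo $N$.} $\Box$
\end{Example}

\section{The Unitarity Conjecture}

A compact quantum group is of {\em Kac type} if its Hopf algebra is involutive.
Monoidal equivalence of compact quantum groups is understood as in [BDV].

\begin{Conjecture}\label{unit}
Let $n\ge2$ and $q>0$, and let $m=q^2+q^{-2}$ be an integer $\ge3$. Then
$PSU_q(n)$ is monoidally equivalent to a compact quantum group of Kac type.
\end{Conjecture}

\begin{Remark}{\rm
Make $\BB_k$ a $C^*$-algebra by declaring the $v_i(a)$ unitary. By
(\ref{beta}), $g_i$ is self-adjoint if and only if $|f(a)|^2=|\Gamma|$ for all
nonzero $a\in H$. We expect this to hold after applying a suitable automorphism
of $\C$ to $f$ and $\beta$, which would imply the conjecture. Statements of
this kind are derived from Stark's conjectures in [AFK].} $\Box$
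\end{Remark}

We now prove the conjecture in some cases with $n=3$. Let $\zeta:=e(1/N)$, let
$\{b_i\}_{i\in\Z/N}$ be the standard basis of $\C^N$, and put
$D_{k,l}b_i:=\zeta^{li}b_{i+k}$. A unit vector $\varphi\in\C^N$ is called
{\em fiducial} if
$$|(\varphi,D_{k,l}\varphi)|^2=\frac1{N+1}\qquad\mbox{for all }(k,l)\ne(0,0).$$
Its orbit consists of $N^2$ equiangular lines. Zauner [Za] conjectured that
fiducial vectors exist for all $N$. Exact ones are known in many dimensions,
including all $N\le15$ [SG].

\begin{Theorem}\label{sic}
Let $N\ge5$ be odd, let $q>0$ satisfy $[3]=N$, and let $\varphi\in\C^N$ be
fiducial.

\noindent
(i) Conjecture \ref{unit} holds for $n=3$ and $m=N-1$.

\noindent
(ii) Suppose that $3\nmid N$, and that $\varphi(sx)=\varphi(x)$ for all $x$,
where $s\in\Z/N$ and $s^2+s+1=0$. Then $SU_q(3)$ is monoidally equivalent to a
compact quantum group of Kac type whose fundamental representation has
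dimension $N$.
\end{Theorem}
\proof We use Kuperberg's presentation [Ku1]. The category $\Rep\,SU_q(3)$ is
the completion, under sums and summands, of the pivotal category generated by
an object $V$, a rotation invariant vertex $\mathbf 1\to V^{\ot3}$, and the
adjoint vertex. The relations say that a circle is $[3]$, a bigon is $[2]$ times
a strand, and a square is the sum of its two planar resolutions. Here
$[2]^2=N+1$.

Choose $c_1,c_2,c_3\in\Z/N$ with invertible differences, for instance $0,1,2$.
Let $V_1,V_2,V_3$ be copies of $\C^N$, and put
$$w:=[2]^{1/2}\sum_{a,x\in\Z/N}\varphi(x)\,
b_{a+c_1x}\ot b_{a+c_2x}\ot b_{a+c_3x}\in V_1\ot V_2\ot V_3 .$$
Label the regions of a diagram by $\Z/3$, starting with $0$ on the left, so
that the label increases by $1$ from the left of each oriented edge to its
right. Assign $V_j$ to an edge between the labels $j-1$ and $j$. Assign $w$ and
its adjoint to the two kinds of vertices, and contract along the edges.

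We check the relations. A circle gives $N=[3]$. Any two indices of a term of
$w$ determine the third, so a bigon gives $[2]I$.

For the square, consider the bilinear form
$B(P,P'):=(w,(P\ot P'\ot1)w)$ on $\End(V_1)\times\End(V_2)$. The number
$B(D_{k,l},D_{k',l'})$ vanishes unless $l'=-l$, $k=(c_1-c_3)y$ and
$k'=(c_2-c_3)y$ for some $y$. In that case it equals
$$[2]\,N\,(\varphi,D_{y,(c_1-c_2)l}\,\varphi).$$
So $B$ has a monomial matrix in the orthonormal bases $N^{-1/2}D_{k,l}$. The
entry corresponding to the identity operators has squared modulus $N+1$. Since
$\varphi$ is fiducial, all other nonzero entries have modulus $1$. The square is
the contraction of two copies of $B$ along $\End(V_2)$. It is therefore the form
$$(P_1,P_2)\mapsto\Tr(P_1P_2)+\Tr(P_1)\Tr(P_2)$$
on $\End(V_1)$, which is the sum of the two resolutions. The same calculation
applies to any ordered pair of the three factors.

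For objects of degree divisible by $3$, the leftmost and rightmost labels agree.
So we obtain a unitary fiber functor on $\Rep\,PSU_q(3)$. It takes the duality
maps to the standard ones of Hilbert spaces, so $u=1$. Woronowicz's duality
theorem [Wo] now gives (i).

In (ii), take $(c_1,c_2,c_3)=(1,s,s^2)$. The differences are invertible, since
$(s-1)(s^2-1)=3$. The substitution $x\mapsto sx$ shows that $w$ is cyclically
invariant. So no labels are needed, and we get a unitary fiber functor with
$u=1$ on all of $\Rep\,SU_q(3)$. \qed

\begin{Corollary}
For $q=1+\sqrt2$, the quantum group $SU_q(3)$ is monoidally equivalent to a
compact quantum group of Kac type with a $7$-dimensional fundamental
representation. The discrete dual of the latter has property (T).
\end{Corollary}
\proof Here $[3]=7$. Let $2\cos\vartheta=-\sqrt{1+\sqrt2}$. Consider the vector
with entry $\sqrt{2+2\sqrt2}$ at $0$, entries $e^{i\vartheta}$ at $1,2,4$, and
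entries $e^{-i\vartheta}$ at $3,5,6$. After normalization it is fiducial [Ap],
and it satisfies Theorem \ref{sic}(ii) with $s=2$. The category
$\Rep\,SU_q(3)$ has property (T), and for a quantum group of Kac type this is
equivalent to property (T) of its dual [Ar, PV]. \qed

\medskip
The unitary fiber functors on $\Rep\,SU_q(n)$, $q\ne1$, which preserve the
classical dimensions were classified in [NY]. The corollary shows that for
$n=3$ there are others, as was known for $n=2$ [BDV].

\section{Questions}

Besides Conjecture \ref{unit}, the natural problems are to determine how far
Theorem \ref{main} extends, and to classify the Hopf algebras which occur in it.

\begin{Question}{\rm
For which simple groups $G$ does integrality of the categorical dimensions of
$\Rep_q(G)$ imply that it is the comodule category of an involutive Hopf
algebra? Is this so for $SL_3$ with $[3]=4$ or $5$?}
\end{Question}

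\begin{Remark}{\rm
Our construction resembles that of the Cartwright--Steger groups [CS], with
$q^2$ in the role of the order of a finite field and $\sigma$ in the role of
its Frobenius map. Those groups act simply transitively on the vertices of a
building, which is rare outside type $A$. So in other types one should perhaps
expect only weak Hopf algebras.} $\Box$
\end{Remark}

\begin{Question}{\rm
Let $n\ge3$ and $m\ge3$. Are there only finitely many involutive Hopf algebras
with comodule category $\Rep_q(PGL_n)$? Can those constructed here be defined
over abelian extensions of $\mathbb Q(q^2)$?}
\end{Question}

\end{document}
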